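\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bt}{\bar\theta}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness for the Navier-Stokes-Fourier equations]
{On the non-uniqueness of finite energy solutions of the Navier-Stokes-Fourier equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

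\begin{abstract}
We prove that the unforced compressible Navier-Stokes-Fourier system with temperature dependent viscosity can have two weak solutions with the same initial data, in dimensions one, two and three. The solutions are bounded, stay away from vacuum and from zero temperature, are strong for positive time, and satisfy the local balances of energy and entropy as equalities. The result covers the ideal gas with the Arrhenius viscosity, or with the viscosity $\theta^\alpha$ for $\alpha>2$ or $\alpha<-1$. It also covers increasing viscosities that meet the hypotheses of the existence theory of Feireisl and Novotn\'y, so uniqueness fails in that theory. The same conclusion holds for incompressible heat-conducting fluids, even in dimension two.
\end{abstract}

\maketitle

\section{Introduction}

The motion of a viscous, compressible and heat-conducting fluid is governed by the Navier-Stokes-Fourier system
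\begin{equation}\label{NSF}
\left\{
\begin{aligned}
&\p_t\rho+\dv(\rho u)=0,\\
&\p_t(\rho u)+\dv(\rho u\otimes u)+\na p=\dv\mathbb S,\\
&\p_t(\rho e)+\dv(\rho eu)-\dv(\kappa\na\theta)+p\dv u=\mathbb S:\na u.
\end{aligned}
\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the temperature $\theta$. The pressure $p$, the internal energy $e$ and the entropy $s$ are smooth functions of $(\rho,\theta)\in(0,\infty)^2$, with $\theta\,ds=de+p\,d(1/\rho)$ and $\p_\theta e>0$. The viscous stress is
$$\mathbb S=\mu(\na u+\na u^{\top})+\lambda(\dv u)I.$$
The coefficients $\mu,\lambda,\kappa$ are smooth functions of $\theta>0$, with $\mu,\kappa>0$, $2\mu+d\lambda\ge0$ and $2\mu+\lambda>0$, where $d$ is the dimension. For \eqref{NSF} we set
$$\nu(\theta)=2\mu(\theta)+\lambda(\theta),\qquad c(\theta)=\p_\theta e(1,\theta).$$

For an incompressible fluid of unit density, $e=e(\theta)$, the pressure is a Lagrange multiplier, and the system becomes
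\begin{equation}\label{INSF}
\left\{
\begin{aligned}
&\p_tu+\dv(u\otimes u)+\na p=\dv\mathbb S,\qquad \dv u=0,\\
&\p_te+\dv(eu)-\dv(\kappa\na\theta)=\mathbb S:\na u.
\end{aligned}
\right.
\end{equation}
For \eqref{INSF} we set $\nu=\mu$ and $c=e'>0$, and $s'=c/\theta$. We study the Cauchy problem for both systems on $\T^d$, where $\T=\R/2\pi\Z$.

Building on the works of Lions \cite{Lions} and Feireisl \cite{Fe}, Feireisl and Novotn\'y \cite{FN} constructed global weak solutions of \eqref{NSF} for large data of finite energy. Their solutions conserve the total energy and satisfy the entropy inequality, and the theory requires a viscosity that depends on the temperature. They also proved that such a solution coincides with the smooth solution as long as the latter exists \cite{FN2}. Global weak solutions of \eqref{INSF} were obtained in \cite{FM,BFM} for coefficients bounded above and below. In one dimension and for constant coefficients, the problem is globally well-posed by Kazhikhov and Shelukhin \cite{KS}, and uniqueness persists for discontinuous data; see \cite{Hoff,ZA,WYZ}.

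On the negative side, Chen, Miao and Zhang \cite{CMZ} showed that the heating term $\mathbb S:\na u$ causes norm inflation for \eqref{NSF} in critical Besov spaces. For the isothermal incompressible equations in three dimensions, non-uniqueness was proved by Buckmaster and Vicol \cite{BV} for solutions without the energy inequality, and by Albritton, Bru\'e and Colombo \cite{ABC} for Leray solutions with a force. The preprints \cite{HWY,HQSZ} remove the force, using unbounded data. For compressible flows, non-uniqueness was obtained in \cite{LQZZ} with a weakened viscosity, and has very recently been announced in \cite{R1,R2} with the classical one. As far as we can tell, these last three works do not concern solutions that obey the energy and entropy balances of a heat-conducting fluid.

It is therefore natural to ask whether the weak solutions of \cite{FN} are determined by their initial data. The same question arises for \eqref{INSF} in two dimensions, where the isothermal equations are well-posed in the energy class. To the best of our knowledge both questions have remained open. We answer them in the negative, within the following much smaller class.

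\begin{Definition}\label{def:adm}
A solution of \eqref{NSF} on $[0,T]\times\T^d$ is \emph{admissible} if it has the following properties.
\begin{itemize}
\item[1.] The functions $\rho,1/\rho,u,\theta,1/\theta$ are bounded, and $(\rho,u,\theta)$ belongs to $C([0,T];L^2)\cap L^2(0,T;H^1)$.
\item[2.] For every $\tau>0$, the derivatives $\p_t(\rho,u,\theta)$ and $\na^2(u,\theta)$ belong to $L^2((\tau,T)\times\T^d)$, and the equations hold almost everywhere.
\item[3.] The system and the balances
\begin{align*}
&\p_t\big(\rho(\tfrac12|u|^2+e)\big)+\dv\big(\rho(\tfrac12|u|^2+e)u+pu-\mathbb Su-\kappa\na\theta\big)=0,\\
&\p_t(\rho s)+\dv\Big(\rho su-\frac{\kappa\na\theta}{\theta}\Big)=\frac{\mathbb S:\na u}{\theta}+\frac{\kappa|\na\theta|^2}{\theta^2}
\end{align*}
hold in the weak sense on $[0,T)\times\T^d$, with their initial values.
\end{itemize}
For \eqref{INSF} we use the same definition with $\rho=1$.
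\end{Definition}

We assume that the constitutive laws satisfy one of two hypotheses.
\begin{itemize}
\item[(H1)] Near $\theta=0$, the functions $c$ and $\kappa$ lie between two positive constants. Moreover, for some $\nu_*,E>0$,
$$\nu=\nu_*e^{E/\theta},\qquad\text{or}\qquad \nu=\nu_*\theta^\alpha\ \text{ with }\alpha>2\text{ or }\alpha<-1.$$
\item[(H2)] The functions $c$ and $\kappa$ are arbitrary, and $\nu=(1+\theta)\omega(\theta)$. Here $\omega$ is smooth and nondecreasing, $\omega=\varepsilon$ on $(0,2]$, $\omega=\frac16$ on $[3,\infty)$, and $\varepsilon>0$ is small enough in terms of $c$ and $\kappa$.
\end{itemize}
For instance, (H1) allows the ideal gas $p=R\rho\theta$, $e=c_V\theta$ with constant $\kappa$. The first law in (H1) is the Arrhenius law commonly used for liquids.

\begin{Theorem}\label{thm:comp}
Let $d\in\{1,2,3\}$ and assume {\rm(H1)} or {\rm(H2)}. There exist $\bt>0$ and $U>0$ with the following property. Let $\rho_0>0$, $w_0$ and $\theta_0>0$ be any functions on $\T$ that are smooth away from $0$ and satisfy
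\begin{equation}\label{data}
(\rho_0,w_0,\theta_0)(x)=(1,\,U\sgn x,\,\bt)\quad\text{near }x=0.
\end{equation}
Then for some $T>0$, the system \eqref{NSF} has two admissible solutions $(\rho^i,u^i,\theta^i)$, $i=1,2$, with the initial data $(\rho_0,w_0e_1,\theta_0)(x_1)$. The temperatures are continuous for $t>0$, and
\begin{equation}\label{distinct}
\bt<\lim_{t\to0^+}\theta^1(t,0)<\lim_{t\to0^+}\theta^2(t,0).
\end{equation}
\end{Theorem}

For incompressible fluids, the jump is placed in the tangential velocity.

\begin{Theorem}\label{thm:inc}
Let $d\in\{2,3\}$ and assume {\rm(H1)} or {\rm(H2)}. There exist $\bt>0$ and $U>0$ such that, for all $w_0,\theta_0$ as above, the system \eqref{INSF} has two admissible solutions on some interval $[0,T]$ with the initial data $(w_0e_2,\theta_0)(x_1)$, and \eqref{distinct} holds.
\end{Theorem}

\begin{Remark}
The theory of \cite{FN,FN2} allows zero bulk viscosity and any $C^1$ shear viscosity with $\mu\approx1+\theta$ and $|\mu'|\le C$. Take $d=3$, any smooth equation of state and conductivity allowed there, and $\mu=\frac34\nu$, $\lambda=-\frac23\mu$ with $\nu$ as in (H2). Admissible solutions are weak solutions in the sense of that theory, so its weak solutions are not unique. Also, our temperatures stay in a compact subset of $(0,\infty)$, outside which the laws may be changed freely. Hence Theorem \ref{thm:inc} gives examples with coefficients bounded above and below, as in \cite{FM,BFM}.
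\end{Remark}

\begin{Remark}\label{rem:data}
The condition \eqref{data} can be met by modifying smooth data on an arbitrarily short interval. Thus for $d=1$ the data with two solutions are dense in the $L^r$ topology, $r<\infty$. If $\rho_0=1$, $\theta_0=\bt$ and $w_0=U\chi(x/\delta)\sgn x$ with a cutoff $\chi$, then $w_0$ is bounded in $BV$ and tends to zero in $B^\sigma_{r,1}$ for $\sigma<1/r$ as $\delta\to0$. For $d=3$ this includes the critical velocity spaces $B^{3/r-1}_{r,1}$ with $2<r<\infty$.

If $w_0$ is odd and $\rho_0,\theta_0$ are even, the solutions have the same symmetry. They then solve the problem in the slab $0<x_1<\pi$ with no-slip and insulated walls. There the data are smooth up to the boundary, and only violate the no-slip condition at $t=0$.
\end{Remark}

\begin{Remark}
Our solutions depend on one space variable, and the proof needs a viscosity that varies strongly with the temperature. It says nothing about constant coefficients in $d\ge2$, or about the laws $\mu,\kappa\sim\theta^\alpha$, $\frac12\le\alpha\le1$, of kinetic theory. We do not know whether the exponents $2$ and $-1$ in (H1) are optimal.
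\end{Remark}

The mechanism starts from that of \cite{CMZ}. There, the high-high interaction of the linear flow $U_0$ in the heating term produces a large low frequency temperature $\theta_1$, and the remainder is controlled in a better space. Let us compute this term for a jump, with $c=\kappa=1$ and constant $\nu$. If $U_0=e^{\nu t\p_x^2}(U\sgn x)$ and $\theta_1=\nu\int_0^te^{(t-\tau)\p_x^2}|\p_xU_0|^2d\tau$, then
$$\theta_1(t,0)=\frac{U^2}{\pi}\int_0^1\Big(\frac{\nu}{\tau(\nu\tau+2-2\tau)}\Big)^{\frac12}d\tau\sim U^2\sqrt{\nu/2}\qquad(\nu\to0).$$
For small $\nu$, the frequencies $(\nu t)^{-1/2}$ of the velocity heat the much lower frequencies $t^{-1/2}$ of the temperature. The resulting rise $h=\theta_1(t,0)$ does not vanish as $t\to0$. Our point is to let it act back on the viscosity. This suggests the relation $h\approx U^2\sqrt{\nu(\bt+h)/2}$, which can have several roots when $\nu$ grows faster than $\theta^2$. When $\nu$ is large and decreasing, a second solution arises instead as a hot slip layer between cold and very viscous fluid. In Section 3 we turn these pictures into two exact self-similar profiles with the same far field. In Section 4 we show that the pressure, the density and the rest of the data only add a remainder which is smaller by a power of $t$.

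Two further ideas are borrowed. Thermal feedback in shear flows is classical: see \cite{Gr,Jo} for runaway and multiple steady states under a prescribed load, and \cite{DH,Tz} for adiabatic shearing. Deducing non-uniqueness from several self-similar solutions, and localizing them by splitting off finitely many unstable modes, is the strategy of Jia and \v Sver\'ak \cite{JS}; see also \cite{GGM}.

\section{Some tools for parabolic systems with self-similar coefficients}

\subsection{Function spaces}

In this section $x$ ranges over $\R$ or over a circle, $\|\cdot\|_r$ is the $L^r$ norm in $x$, and
$$0<T\le1,\qquad \tfrac14<\gamma<\tfrac12.$$
With $J_t=(t/4,t)$, we define the scaling invariant quantities
\begin{align*}
|f|_t&=t^{\frac14}\|f\|_{L^2(J_t;L^2)},\\
\langle z\rangle_t&=t^{\frac14}\|z_x\|_{L^\infty(J_t;L^2)}+\|z_x\|_{L^2(J_t;L^\infty)}+|z_{xx}|_t.
\end{align*}
H\"older's inequality gives
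\begin{equation}\label{prod}
|z_x\tilde z_x|_t\le\langle z\rangle_t\langle\tilde z\rangle_t,\qquad |z_x|_t\le t^{\frac12}\langle z\rangle_t.
\end{equation}

\begin{Definition}
The space $Y_T$ consists of the functions $f$ with
$$\|f\|_{Y_T}=\sup_{0<t\le T}t^{-\gamma}|f|_t<\infty.$$
The space $X_T$ consists of the functions $\zeta\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$ with $\zeta(0)=0$ and $\|\zeta\|_{X_T}=\|\zeta_t\|_{Y_T}+\|\zeta_{xx}\|_{Y_T}<\infty$.
\end{Definition}

\begin{Lemma}\label{lem:emb}
For $0<t\le T$ we have $\|f\|_{L^2(0,t;L^2)}\le Ct^{\gamma-\frac14}\|f\|_{Y_T}$ and
$$t^{-\frac14}\|\zeta(t)\|_2+\|\zeta(t)\|_\infty+\langle\zeta\rangle_t\le Ct^\gamma\|\zeta\|_{X_T},$$
where $C$ does not depend on $T$.
\end{Lemma}

\begin{proof}
The first bound follows by summing over the intervals $J_{4^{-n}t}$, since $\gamma>\frac14$. We apply it to $\zeta_t$ and $\zeta_{xx}$, and use
$$\zeta(t)=\int_0^t\zeta_t\,d\tau,\qquad\|\zeta_x(t)\|_2^2=-2\int_0^t\!\!\int\zeta_t\cdot\zeta_{xx}\,dx\,d\tau.$$
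This gives $t^{-\frac14}\|\zeta(t)\|_2+t^{\frac14}\|\zeta_x(t)\|_2\le Ct^\gamma\|\zeta\|_{X_T}$. The remaining bounds follow from $\|g\|_\infty\le C(t^{-\frac14}\|g\|_2+t^{\frac14}\|g_x\|_2)$, applied to $\zeta$ and to $\zeta_x$.
\end{proof}

\subsection{Linear estimates}

Let $a,b,g$ be smooth real $2\times2$ matrix functions on $\R$. Assume that $a$ is diagonal, with diagonal entries between two positive constants, and that $a',b,g$ are Schwartz functions. We consider
\begin{equation}\label{L}
\cL=\p_t-a\Big(\frac x{\sqrt t}\Big)\p_x^2-\frac1{\sqrt t}\,b\Big(\frac x{\sqrt t}\Big)\p_x-\frac1t\,g\Big(\frac x{\sqrt t}\Big).
\end{equation}
The lower order terms are of critical size, and no stability is assumed.

\begin{Proposition}\label{prop:lin}
For all but finitely many $\gamma\in(\frac14,\frac12)$, there is a linear operator $\cR:Y_T(\R)\to X_T(\R)$ with $\cL\cR=I$, whose norm is bounded independently of $T$.
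\end{Proposition}

\begin{proof}
By parabolic scaling we may take $T=1$.

\medskip\noindent{\bf Step 1.} The evolution over $J=(\frac14,1)$.

On $J\times\R$ the coefficients of $\cL$ and all their derivatives are bounded. Hence the energy method applies to the problem $\cL\zeta=f$, $\zeta(\frac14)=\xi$. For $\xi\in L^2$ and $f\in L^2(J;H^{-1})$, it gives a unique solution in $C(\bar J;L^2)\cap L^2(J;H^1)$, which depends continuously on $(\xi,f)$. It also gives
\begin{equation}\label{reg}
\begin{aligned}
\|\zeta(1)\|_{H^1}&\le C\big(\|\xi\|_2+|f|_1\big),\\
|\zeta_t|_1+|\zeta_{xx}|_1&\le C\big(\|\xi\|_{H^1}+|f|_1\big).
\end{aligned}
\end{equation}
We write $\zeta(1)=S\xi+Gf$.

Let $\zeta^0$ solve $\zeta^0_t=(a\zeta^0_x)_x$ with $\zeta^0(\frac14)=\xi$, and put $S_0\xi=\zeta^0(1)$. Then $\|S_0\|\le1$ on $L^2$. We claim that $S-S_0$ is compact. If $f=0$, then
$$\cL(\zeta-\zeta^0)=(\beta_1\zeta^0)_x+\beta_2\zeta^0,$$
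where $\beta_1,\beta_2$ are bounded and tend to zero as $|x|\to\infty$, uniformly in $t\in J$. Let $\xi$ tend weakly to zero in $L^2$. Then $\zeta^0$ tends weakly to zero in $L^2(J;H^1)\cap H^1(J;H^{-1})$, and so strongly in $L^2(J;L^2_{\rm loc})$ by the Aubin-Lions lemma. The right-hand side thus tends to zero in $L^2(J;H^{-1})$, which proves the claim.

\medskip\noindent{\bf Step 2.} The spectral splitting.

Let $(D\xi)(x)=\xi(2x)$ and $M=DS$. Since $\|DS_0\|\le2^{-1/2}$ and $M-DS_0$ is compact, the spectrum of $M$ outside the unit disc is a finite set. Fix $\gamma$ such that the circle of radius $R=4^\gamma$ does not meet it. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle. They are real, and there are $R_-<R<R_+$ such that
$$\|M^k\Pi_-\|\le CR_-^k,\qquad\|M^{-k}\Pi_+\|\le CR_+^{-k}\qquad(k\ge0).$$

\medskip\noindent{\bf Step 3.} The construction of $\cR$.

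Let $\|f\|_{Y_1}\le1$. For $n\ge0$ and $t\in J$, put $f_n(t,x)=4^{-n}f(4^{-n}t,2^{-n}x)$. Then $|f_n|_1=|f|_{4^{-n}}\le R^{-n}$. We set $\phi_n=DGf_{n+1}$ and
$$\xi_n=\sum_{k\ge0}M^k\Pi_-\phi_{n+k}-\sum_{k=1}^nM^{-k}\Pi_+\phi_{n-k}.$$
Summing geometric series, we find $\|\xi_n\|_2\le CR^{-n}$. Moreover,
\begin{equation}\label{match}
\xi_n=M\xi_{n+1}+\phi_n=D(S\xi_{n+1}+Gf_{n+1}).
\end{equation}
Hence $\|\xi_n\|_{H^1}\le CR^{-n}$ by \eqref{reg}.

Let $\zeta_n$ solve $\cL\zeta_n=f_n$ on $J$ with $\zeta_n(\frac14)=\xi_n$, and define $\zeta(t,x)=\zeta_n(4^nt,2^nx)$ for $t\in J_{4^{-n}}$. By \eqref{match} these pieces agree at the endpoints, and by scaling $\cL\zeta=f$. By \eqref{reg} and the energy estimate,
$$t^{-\frac14}\|\zeta(t)\|_2+|\zeta_t|_t+|\zeta_{xx}|_t\le Ct^\gamma.$$
Thus $\zeta\in X_1$, and we set $\cR f=\zeta$.
\end{proof}

\section{Non-uniqueness of the self-similar profiles}

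\subsection{Reformulation of the equation}

Near the jump and for short times, both systems are governed by
\begin{equation}\label{red}
u_t=(\nu(\theta)u_x)_x,\qquad c(\theta)\theta_t=(\kappa(\theta)\theta_x)_x+\nu(\theta)u_x^2.
\end{equation}
We look for solutions $(u,\theta)=(W,\Theta)(y)$ with $y=x/\sqrt t$. This leads to
\begin{equation}\label{ode}
(\nu W')'+\frac y2W'=0,\qquad(\kappa\Theta')'+\frac y2c\,\Theta'+\nu W'^2=0,
\end{equation}
where the coefficients are evaluated at $\Theta(y)$. Given $\bt>0$, a \emph{profile of height $h>0$} is a solution of \eqref{ode} on $[0,\infty)$ with
$$W(0)=\Theta'(0)=0,\quad W'(0)>0,\quad\Theta(0)=\bt+h,\quad\Theta(\infty)=\bt.$$
We write $U=W(\infty)$.

Introduce the stress $\sigma=\nu W'$, the heat flux $q=-\kappa\Theta'$, and $\sigma_0=\sigma(0)$. Integrating \eqref{ode}, we get
\begin{equation}\label{formulas}
\sigma(y)=\sigma_0\exp\Big(-\int_0^y\frac{\eta\,d\eta}{2\nu}\Big),\qquad q(y)=\int_0^y\mathcal E(\eta,y)\frac{\sigma^2}{\nu}(\eta)\,d\eta,
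\end{equation}
where $\mathcal E(\eta,y)=\exp\big(-\int_\eta^y\frac{\tau c}{2\kappa}d\tau\big)$. In particular $W$ increases, $\Theta$ decreases, and $W',\Theta'$ have Gaussian decay. By \eqref{ode}, so do all higher derivatives. Extending $W$ as an odd function and $\Theta$ as an even one gives a smooth solution on $\R$.

\subsection{The choice of parameters}

Let $0<h_1<h_2$, and suppose that $K^{-1}\le c,\kappa\le K$ on $I=[\bt,\bt+h_2]$. We denote
$$\nu_0=\nu(\bt),\quad\nu_1=\nu(\bt+h_1),\quad\nu_2=\nu(\bt+h_2),\quad\tilde\nu=\nu(\bt+h_2/2),$$
and $r=h_2\tilde\nu/h_1$, $\ell=\log(e+\nu_0)$. We consider two conditions.
\begin{itemize}
\item[(A)] The function $\nu$ is nondecreasing on $I$, $\nu_2\le1$, and
$$\frac{h_2\sqrt{\nu_1\nu_2}}{h_1\tilde\nu}\le\delta.$$
\item[(B)] The function $\nu$ is nonincreasing on $I$, $\nu_2\ge1$, $\nu_0\le2\nu_1$, and
$$\ell\Big(\frac r{\nu_0}+\frac{r^2}{\nu_2^3}\Big)\le\delta.$$
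\end{itemize}

\begin{Proposition}\label{prop:profiles}
There is $\delta=\delta(K)>0$ such that, if {\rm(A)} or {\rm(B)} holds, then there are two profiles with the same value of $U$, whose heights lie in $(0,h_1)$ and $(h_1,h_2)$ respectively.
\end{Proposition}

Theorems \ref{thm:comp} and \ref{thm:inc} use the constitutive laws only through this proposition. Its hypotheses are met by the next lemma.

\begin{Lemma}\label{lem:param}
Under {\rm(H1)} or {\rm(H2)}, one can choose $\bt,h_1,h_2$ and $K$ so that {\rm(A)} or {\rm(B)} holds with $\delta=\delta(K)$.
\end{Lemma}

\begin{proof}
Under (H2), take $\bt=h_1=1$ and $h_2=4$. Then $K$ does not depend on $\varepsilon$, and $\nu_1=3\varepsilon$, $\tilde\nu=\frac23$, $\nu_2=1$. The quotient in (A) equals $6\sqrt{3\varepsilon}$.

Under (H1) we let $\bt\to0$. In each of the following cases, $K$ remains bounded.

If $\nu=\nu_*\theta^\alpha$ with $\alpha>2$, fix $h_2$ so small that $\nu(2h_2)\le1$, and take $h_1=\bt$. The quotient in (A) is $O(\bt^{\alpha/2-1})$.

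If $\nu=\nu_*\theta^{-\beta}$ with $\beta>1$, take $h_1=(2^{1/\beta}-1)\bt$ and $h_2=\bt^{3/4}$. Then $\nu_0=2\nu_1$, $\nu_2\to\infty$, $\ell=O(|\log\bt|)$, and
$$r/\nu_0=O\big(\bt^{(\beta-1)/4}\big),\qquad r^2/\nu_2^3=O\big(\bt^{(3\beta-2)/4}\big).$$
Hence (B) holds for small $\bt$.

If $\nu=\nu_*e^{E/\theta}$, take $h_1=\bt^2/(2E)$ and $h_2=\bt/4$. Then $\nu_0\le e^{1/2}\nu_1$, $\nu_2\to\infty$, $\ell=O(\bt^{-1})$, and
$$r/\nu_0=O\big(\bt^{-1}e^{-E/(9\bt)}\big),\qquad r^2/\nu_2^3=O\big(\bt^{-2}e^{-28E/(45\bt)}\big).$$
Again (B) holds for small $\bt$.
\end{proof}

\subsection{The lower bound estimate of $U$}

In this subsection and the next, $C$ depends only on $K$. We first collect some facts valid for every profile of height $h\le h_2$.

Let $\Gamma(\eta)=\int_\eta^\infty\mathcal E(\eta,y)\kappa^{-1}dy$. Since
$$e^{-K^2(y^2-\eta^2)/4}\le\mathcal E(\eta,y)\le e^{-(y^2-\eta^2)/(4K^2)},$$
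we have
\begin{equation}\label{Gamma}
\frac{C^{-1}}{1+\eta}\le\Gamma(\eta)\le\frac C{1+\eta},\qquad\int_0^y\mathcal E(\eta,y)\,d\eta\le\frac C{1+y}.
\end{equation}
By \eqref{formulas} and Fubini's theorem, for every $y_1\ge0$,
\begin{equation}\label{heat}
\Theta(y_1)-\bt=q(y_1)\Gamma(y_1)+\int_{y_1}^\infty\frac{\sigma^2}\nu\,\Gamma\,dy.
\end{equation}
Taking $y_1=0$ gives
\begin{equation}\label{height}
C^{-1}h\le\int_0^\infty\frac{\sigma^2}{\nu}\,\frac{dy}{1+y}\le Ch.
\end{equation}
On $[0,1]$ we thus have $|\Theta'|\le K\int_0^1\sigma^2/\nu\,dy\le Ch$. So there is $y_*=y_*(K)\in(0,1]$ such that
\begin{equation}\label{core}
\Theta\ge\bt+h/2\quad\text{on }[0,y_*].
\end{equation}
Finally, $\sigma'=-\frac y2W'$ yields
$$\sigma_0=\frac12\int_0^\infty yW'\,dy,\qquad\int_0^\infty y^2W'\,dy=2\int_0^\infty\nu W'\,dy.$$
By the Cauchy-Schwarz inequality,
\begin{equation}\label{stress}
\sigma_0^2\le\tfrac12U^2\sup_y\nu(\Theta(y)).
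\end{equation}

Now consider a profile of height $h_1$.

\medskip
$\bullet$ {\bf Case (A).} Here $\nu\le\nu_1$. By \eqref{height} and \eqref{stress},
$$h_1\le C\int_0^\infty\sigma W'\,dy\le C\sigma_0U\le CU^2\sqrt{\nu_1},$$
and therefore
\begin{equation}\label{lowA}
U^2\ge\frac{h_1}{C\sqrt{\nu_1}}.
\end{equation}

$\bullet$ {\bf Case (B).} Every profile of height at most $h_2$ has $\nu\le\nu_0$, and hence $\sigma\le\sigma_0e^{-y^2/(4\nu_0)}$. If $\Theta(y_1)\le\bt+h_1$, then also $\nu\ge\nu_0/2$ on $[y_1,\infty)$. In that case
\begin{equation}\label{cold}
\int_{y_1}^\infty\frac{\sigma^2}\nu\,\Gamma\,dy\le\frac{C\sigma_0^2}{\nu_0}\int_0^\infty\frac{e^{-y^2/(2\nu_0)}}{1+y}\,dy\le\frac{C\ell\sigma_0^2}{\nu_0}.
\end{equation}
For the height $h_1$ we may take $y_1=0$. Then \eqref{heat}, \eqref{cold} and \eqref{stress} give
\begin{equation}\label{lowB}
U^2\ge\frac{h_1}{C\ell}.
\end{equation}

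\subsection{The upper bound estimate of $U$}

Consider a profile of height $h_2$.

\medskip
$\bullet$ {\bf Case (A).} Put $y_1=y_*\sqrt{\tilde\nu}\le y_*$. By \eqref{core}, we have $\nu\ge\tilde\nu$ on $[0,y_1]$. Using $W'=\sigma/\nu$ on this interval and $W'=-2\sigma'/y$ beyond it, we obtain
$$U\le\frac{\sigma_0y_1}{\tilde\nu}+\frac{2\sigma_0}{y_1}\le\frac{C\sigma_0}{\sqrt{\tilde\nu}}.$$
Next, $\sigma^2/\nu=-(\sigma^2)'/y$. Since $\nu\le\nu_2\le1$, we also have $\sigma(\sqrt{\nu_2})^2\le e^{-1/2}\sigma_0^2$. Hence \eqref{height} gives
$$Ch_2\ge\int_0^{\sqrt{\nu_2}}\frac{-(\sigma^2)'}{y(1+y)}\,dy\ge\frac{(1-e^{-1/2})\sigma_0^2}{2\sqrt{\nu_2}}.$$
Combining these two estimates with (A), we arrive at
\begin{equation}\label{upA}
U^2\le\frac{Ch_2\sqrt{\nu_2}}{\tilde\nu}\le C\delta\,\frac{h_1}{\sqrt{\nu_1}}.
\end{equation}

$\bullet$ {\bf Case (B).} On $[0,y_*]$ we have $1\le\nu\le\tilde\nu$ by \eqref{core}, and so $\sigma\ge e^{-1/4}\sigma_0$ there. Then \eqref{height} implies
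\begin{equation}\label{s0}
\sigma_0^2\le Ch_2\tilde\nu=Crh_1.
\end{equation}
Define $y_1$ by $\Theta(y_1)=\bt+h_1$. By \eqref{cold}, \eqref{s0} and (B), the integral in \eqref{heat} is at most $C\delta h_1$, which is less than $h_1/2$ for small $\delta$. On the other hand, $\sigma^2/\nu\le\sigma_0^2/\nu_2$ everywhere. So \eqref{formulas} and \eqref{Gamma} give
$$\frac{h_1}2\le q(y_1)\Gamma(y_1)\le\frac{C\sigma_0^2}{\nu_2(1+y_1)^2}.$$
Together with \eqref{s0}, this shows that $y_1^2\le Cr/\nu_2$. Splitting $U=\int_0^\infty\sigma/\nu\,dy$ at $y_1$, we find
$$U\le\frac{\sigma_0y_1}{\nu_2}+\frac{2\sigma_0}{\nu_0}\int_0^\infty e^{-y^2/(4\nu_0)}dy\le\sigma_0\Big(\frac{y_1}{\nu_2}+\frac C{\sqrt{\nu_0}}\Big).$$
Consequently,
\begin{equation}\label{upB}
U^2\le Crh_1\Big(\frac r{\nu_2^3}+\frac1{\nu_0}\Big)\le C\delta\,\frac{h_1}{\ell}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:profiles}}

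Compare \eqref{lowA} with \eqref{upA}, and \eqref{lowB} with \eqref{upB}. If $\delta=\delta(K)$ is small, there is $U_*>0$ such that
\begin{equation}\label{fold}
\begin{aligned}
&U>U_*\quad\text{for every profile of height }h_1,\\
&U<U_*\quad\text{for every profile of height }h_2.
\end{aligned}
\end{equation}

Let $\mathcal K$ be the set of continuous functions $\Theta:[0,\infty)\to I$, with the uniform norm. For $\Theta\in\mathcal K$, define $\hat\sigma$ and $\hat q$ by \eqref{formulas} with $\sigma_0=1$, the coefficients being evaluated at $\Theta$. Put $H=\int_0^\infty\hat q/\kappa\,dy$. For $h\in[0,h_2]$, set
$$\mathcal T(\Theta,h)(y)=\bt+\frac hH\int_y^\infty\frac{\hat q}\kappa\,d\eta,\qquad\cU(\Theta,h)=\sqrt{\frac hH}\int_0^\infty\frac{\hat\sigma}\nu\,dy.$$
The coefficients are bounded above and below on $I$. Hence, uniformly on $\mathcal K$, the number $H$ is bounded below and $\hat\sigma,\hat q$ are bounded by a Gaussian. It follows that $\mathcal T$ and $\cU$ are continuous. By the Arzel\`a-Ascoli theorem, $\mathcal T$ maps $\mathcal K\times[0,h_2]$ into a compact subset of $\mathcal K$.

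If $\Theta=\mathcal T(\Theta,h)$ with $h>0$, then $\Theta$ and $W(y)=\sqrt{h/H}\int_0^y\hat\sigma/\nu\,d\eta$ form a profile of height $h$, with $U=\cU(\Theta,h)$.

Let $\pi_1$ be the nearest point projection of $\R$ onto $[0,h_1]$. By Schauder's theorem, the map
$$(\Theta,h)\longmapsto\big(\mathcal T(\Theta,h),\ \pi_1(h+U_*-\cU(\Theta,h))\big)$$
has a fixed point in $\mathcal K\times[0,h_1]$. If $h=0$, then $U_*\le\cU=0$, which is false. If $h=h_1$, then $\cU\le U_*$, contrary to \eqref{fold}. Thus $0<h<h_1$, and so $\cU=U_*$.

Similarly, let $\pi_2$ be the projection onto $[h_1,h_2]$. The map
$$(\Theta,h)\longmapsto\big(\mathcal T(\Theta,h),\ \pi_2(h+\cU(\Theta,h)-U_*)\big)$$
has a fixed point in $\mathcal K\times[h_1,h_2]$. The value $h=h_1$ would force $\cU\le U_*$, and $h=h_2$ would force $\cU\ge U_*$. Both are excluded by \eqref{fold}. Hence $h_1<h<h_2$ and $\cU=U_*$, which gives the second profile.\qed

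\section{Non-uniqueness of the heat-conductive flows}

We fix $\bt$ and $U=U_*$ as in Section 3. We will show that \emph{every} profile $Z=(W,\Theta)$ with $W(\infty)=U$ gives rise to an admissible solution with the prescribed data. From now on, constants may depend on $Z$ and on the data, but not on $T$.

\subsection{Reformulation of the equation}

For \eqref{NSF} we seek a solution depending only on $(t,x_1)$, with velocity parallel to $e_1$, and we use the mass coordinate $x$. Let $\Phi_0$ be the inverse of $x_1\mapsto\int_0^{x_1}\rho_0$, and put $v_0=\Phi_0'$ and $z_0=(w_0,\theta_0)\circ\Phi_0$. These are functions on a circle of length $\int_\T\rho_0$. Near $0$ we have $\Phi_0(x)=x$, so $v_0=1$ and $z_0=(U\sgn x,\bt)$ there.

Regard $p$ and $e$ as functions of $v=1/\rho$ and $\theta$, and let $u$ now denote the scalar velocity. The system becomes
\begin{equation}\label{lag}
\left\{
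\begin{aligned}
&v=v_0+V,\qquad V=\iota\int_0^tu_x\,d\tau,\\
&u_t=\Big(\frac{\nu u_x}v\Big)_x-\iota\,p_x,\\
&e_\theta\theta_t=\Big(\frac{\kappa\theta_x}v\Big)_x+\frac{\nu u_x^2}v-\iota(p+e_v)u_x,
\end{aligned}
\right.
\end{equation}
with $\iota=1$. For \eqref{INSF} we seek a shear flow $u(t,x_1)e_2$ with constant pressure. This gives \eqref{lag} with $\iota=0$, $v_0=1$ and $x=x_1$. We treat both cases together.

With $z=(u,\theta)$, the last two equations take the form
$$z_t=A(v,\theta)z_{xx}+Q(v,\theta)[z_x,z_x]+P,$$
where $Q$ is symmetric bilinear and
\begin{gather*}
A=\operatorname{diag}\Big(\frac\nu v,\frac\kappa{ve_\theta}\Big),\qquad Q[z_x,z_x]=\Big(\frac{\nu'\theta_xu_x}v,\ \frac{\kappa'\theta_x^2+\nu u_x^2}{ve_\theta}\Big),\\
P=-\frac{v_x}vAz_x-\iota\Big(p_vv_x+p_\theta\theta_x,\ \frac{(p+e_v)u_x}{e_\theta}\Big).
\end{gather*}
We denote
$$\cN(z)=A(v_0,\theta)z_{xx}+Q(v_0,\theta)[z_x,z_x].$$
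Where $v_0=1$, the equation $z_t=\cN(z)$ is exactly \eqref{red}.

\subsection{The choice of the leading part}

Let $\chi$ be a smooth even cutoff with $0\le\chi\le1$ and $\chi=1$ near $0$, supported in an interval where \eqref{data} holds. We define
$$z^0(t,x)=z_0(x)+\chi(x)\Big(Z\Big(\frac x{\sqrt t}\Big)-(U\sgn x,\bt)\Big).$$
This function is smooth for $t>0$, and it equals $Z(x/\sqrt t)$ where $\chi=1$. Outside any neighborhood of $x=0$, the difference $z^0-z_0$ and its derivatives are $O(t)$. The function $z^0$ is bounded, its second component is bounded below by a positive constant, and $z^0(t)\to z_0$ in $L^2$. Since $Z'$ is a Schwartz function,
\begin{equation}\label{z0}
\langle z^0\rangle_t\le C\qquad(0<t\le1).
\end{equation}

We decompose $z=z^0+\zeta$ and put $\cL^\sharp=\p_t-\cN'(z^0)$. Then \eqref{lag} is equivalent to
\begin{equation}\label{rem}
\cL^\sharp\zeta=F_1+F_2(\zeta)+F_3(\zeta),
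\end{equation}
where
\begin{align*}
F_1&=\cN(z^0)-z^0_t,\\
F_2(\zeta)&=\cN(z^0+\zeta)-\cN(z^0)-\cN'(z^0)\zeta,\\
F_3(\zeta)&=\big(A(v,\theta)-A(v_0,\theta)\big)z_{xx}+\big(Q(v,\theta)-Q(v_0,\theta)\big)[z_x,z_x]+P.
\end{align*}

\subsection{The estimate of the linearized operator}

Where $\chi=1$, the operator $\cL^\sharp$ coincides with an operator $\cL$ of the form \eqref{L}. Its coefficients are
\begin{gather*}
a=A(1,\Theta),\qquad b\,\xi=2Q(1,\Theta)[Z',\xi],\\
g\,\xi=\xi_2\big(\p_\theta A(1,\Theta)Z''+\p_\theta Q(1,\Theta)[Z',Z']\big),
\end{gather*}
and they satisfy the assumptions of Section 2. We fix $\gamma$ and $\cR$ as in Proposition \ref{prop:lin}.

\begin{Lemma}\label{lem:inv}
For small $T$, the operator $\cL^\sharp$ has a linear right inverse $\cR^\sharp:Y_T\to X_T$ on the circle, whose norm is bounded independently of $T$.
\end{Lemma}

\begin{proof}
Let $a_1(x)$ be the value of $A$ at the initial data, which is a smooth function on the circle. Put $\cL_1=\p_t-a_1\p_x^2$, and let $\zeta=\cR_1f$ solve $\cL_1\zeta=f$, $\zeta(0)=0$. Testing with $\zeta_{xx}$ gives
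$$\|(\zeta_t,\zeta_{xx})\|_{L^2(0,t;L^2)}\le C\|f\|_{L^2(0,t;L^2)}.$$
By Lemma \ref{lem:emb}, $\cR_1:Y_T\to X_T$ is bounded uniformly in $T$.

Choose smooth even functions with $\psi_1^2+\psi_2^2=1$, such that $\psi_1=1$ near $0$ and $\chi=1$ near the support of $\psi_1$. Set
$$\cR'f=\psi_1\cR(\psi_1f)+\psi_2\cR_1(\psi_2f).$$
By Lemma \ref{lem:emb}, this operator is uniformly bounded from $Y_T$ to $X_T$.

On the support of $\psi_1$ we have $\cL^\sharp=\cL$. On the support of $\psi_2$,
$$\cL^\sharp-\cL_1=O(t)\p_x^2+O(1)\p_x+O(1).$$
The commutators $[\cL^\sharp,\psi_j]$ are first order operators with bounded coefficients, because $\psi_j'$ vanishes near $0$. By \eqref{prod} and Lemma \ref{lem:emb},
$$t|\zeta_{xx}|_t+|\zeta_x|_t+|\zeta|_t\le Ct^{\frac12+\gamma}\|\zeta\|_{X_T}.$$
Therefore $\|\cL^\sharp\cR'-I\|_{Y_T\to Y_T}\le CT^{1/2}$. For small $T$ we may take $\cR^\sharp=\cR'(\cL^\sharp\cR')^{-1}$.
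\end{proof}

\subsection{The estimates of $F_i$ $(i=1,2,3)$}

Let $\zeta,\tilde\zeta$ belong to the closed unit ball of $X_T$. By Lemma \ref{lem:emb} and \eqref{z0}, the function $z=z^0+\zeta$ satisfies $\langle z\rangle_t\le C$. For small $T$, its second component stays in a fixed compact subset of $(0,\infty)$.

\medskip
$\bullet$ {\bf The estimate of $F_1$.} This term vanishes where $\chi=1$ and is bounded elsewhere. Hence
\begin{equation}\label{F1}
|F_1|_t\le Ct^{\frac34}.
\end{equation}

$\bullet$ {\bf The estimate of $F_2$.} For $\xi,\eta\in X_T$, differentiating $\cN$ twice gives the pointwise bound
\begin{align*}
|\cN''(z)[\xi,\eta]|\le C\Big(&|\xi||\eta|\big(|z_{xx}|+|z_x|^2\big)+|\xi||\eta_{xx}|+|\eta||\xi_{xx}|\\
&+|z_x|\big(|\xi||\eta_x|+|\eta||\xi_x|\big)+|\xi_x||\eta_x|\Big).
\end{align*}
We bound the undifferentiated factors in $L^\infty$, and use \eqref{prod} and Lemma \ref{lem:emb}. This gives
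$$\big|\cN''(z)[\xi,\eta]\big|_t\le Ct^{2\gamma}\|\xi\|_{X_T}\|\eta\|_{X_T}.$$
Since $F_2(0)=0$ and $F_2'(0)=0$, Taylor's formula yields
\begin{equation}\label{F2}
|F_2(\zeta)|_t\le Ct^{2\gamma},\qquad|F_2(\zeta)-F_2(\tilde\zeta)|_t\le Ct^{2\gamma}\|\zeta-\tilde\zeta\|_{X_T}.
\end{equation}

$\bullet$ {\bf The estimate of $F_3$.} Put $t_n=4^{-n}t$. Summing over the intervals $J_{t_n}$, we get
$$\|V(t)\|_\infty\le\sum_{n\ge0}t_n^{\frac12}\langle z\rangle_{t_n},\qquad\|V_x(t)\|_2\le\sum_{n\ge0}t_n^{\frac14}\langle z\rangle_{t_n}.$$
As $V$ is linear in $z$, it follows that
\begin{equation}\label{V}
\begin{aligned}
\|V(t)\|_\infty+t^{\frac14}\|V_x(t)\|_2&\le Ct^{\frac12},\\
\|(V-\tilde V)(t)\|_\infty+t^{\frac14}\|(V-\tilde V)_x(t)\|_2&\le Ct^{\frac12+\gamma}\|\zeta-\tilde\zeta\|_{X_T},
\end{aligned}
\end{equation}
where $\tilde V$ corresponds to $\tilde\zeta$. In particular, $v$ stays in a fixed compact subset of $(0,\infty)$ for small $T$.

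Now $F_3$ is a finite sum of terms, each of which is a smooth function of $(x,V,\theta)$ multiplied by one of
$$Vz_{xx},\qquad Vz_x\otimes z_x,\qquad V_xz_x,\qquad V_x,\qquad z_x,\qquad1.$$
By \eqref{prod} and \eqref{V}, each of these is $O(t^{1/2})$ in $|\cdot|_t$. For the third one, we use
$$|V_xz_x|_t\le t^{\frac14}\|V_x\|_{L^\infty(J_t;L^2)}\|z_x\|_{L^2(J_t;L^\infty)}.$$
To estimate a difference, we change one factor at a time. By Lemma \ref{lem:emb} and \eqref{V}, each change contributes an extra factor $Ct^\gamma\|\zeta-\tilde\zeta\|_{X_T}$. Thus
\begin{equation}\label{F3}
|F_3(\zeta)|_t\le Ct^{\frac12},\qquad|F_3(\zeta)-F_3(\tilde\zeta)|_t\le Ct^{\frac12+\gamma}\|\zeta-\tilde\zeta\|_{X_T}.
\end{equation}

\subsection{Proof of Theorems \ref{thm:comp} and \ref{thm:inc}}

\mbox{}

\medskip\noindent{\bf Step 1.} The construction of the remainder.

Let $\Psi(\zeta)=\cR^\sharp(F_1+F_2(\zeta)+F_3(\zeta))$. By Lemma \ref{lem:inv}, \eqref{F1}, \eqref{F2} and \eqref{F3}, on the unit ball of $X_T$ we have
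\begin{align*}
\|\Psi(\zeta)\|_{X_T}&\le C\big(T^{\frac12-\gamma}+T^\gamma\big),\\
\|\Psi(\zeta)-\Psi(\tilde\zeta)\|_{X_T}&\le CT^\gamma\|\zeta-\tilde\zeta\|_{X_T}.
\end{align*}
For small $T$, the map $\Psi$ is a contraction of this ball, and its fixed point solves \eqref{rem}. Hence $z=z^0+\zeta$ and $v=v_0+V$ solve \eqref{lag} almost everywhere, with
\begin{equation}\label{final}
\|z(t)-z^0(t)\|_\infty\le Ct^\gamma,\qquad\|z_x(t)\|_2\le Ct^{-\frac14},\qquad\|v_x(t)\|_2\le C.
\end{equation}
Moreover $v,z\in C([0,T];L^2)$, and they take the initial values $v_0,z_0$.

\medskip\noindent{\bf Step 2.} The admissibility.

If $\iota=0$, we have already obtained a solution of \eqref{INSF}. If $\iota=1$, put
$$\Phi(t,x)=\Phi_0(x)+\int_0^tu(\tau,x)\,d\tau.$$
Then $\Phi_t=u$ and $\Phi_x=v$, so $(t,x)\mapsto(t,\Phi(t,x))$ is bi-Lipschitz onto $[0,T]\times\T$. We transport $(1/v,u,\theta)$ by this map, under which $\p_{x_1}=v^{-1}\p_x$ and the material derivative becomes $\p_t$. The result is a solution of \eqref{NSF} that depends only on $(t,x_1)$.

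In both cases, property 1 of Definition \ref{def:adm} follows from \eqref{final}. Property 2 holds because, for $\tau>0$, the functions $z_t$, $z_{xx}$ and $v_xz_x$ are square integrable on $\{t>\tau\}$. This regularity justifies the chain rule for $t>0$. So the energy and entropy balances follow there from the equations and the relation defining $s$. By property 1, all the fluxes and source terms are integrable up to $t=0$, and the densities of mass, momentum, energy and entropy are continuous in time with values in $L^1$. Writing the weak formulations on $(\tau,T)$ and letting $\tau\to0$, we obtain property 3.

\medskip\noindent{\bf Step 3.} The two solutions are different.

The temperature is continuous for $t>0$. Since $u$ is bounded, the point $x_1=0$ corresponds at time $t$ to a coordinate $x(t)=O(t)$. By \eqref{final}, the temperature at this point is
$$\Theta\big(x(t)/\sqrt t\big)+O(t^\gamma)\longrightarrow\Theta(0)=\bt+h\qquad(t\to0^+),$$
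where $h$ is the height of $Z$.

We apply this construction to the two profiles given by Proposition \ref{prop:profiles} and Lemma \ref{lem:param}, and take the smaller of the two existence times. The resulting admissible solutions have the same initial data. The two heights are positive and lie on opposite sides of $h_1$, so \eqref{distinct} holds. This proves both theorems.

It remains to justify the symmetry stated in Remark \ref{rem:data}. For symmetric data, the operators $M$, $\Pi_\pm$, $\cR$, $\cR_1$ and the map $\Psi$ all commute with the reflection $(u,\theta)(x)\mapsto(-u,\theta)(-x)$. The unique fixed point of $\Psi$ in the unit ball is therefore symmetric.\qed

\end{document}
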